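\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Hull}{\mathsf{Hull}}
\newcommand{\Fol}{\textup{F\o l}}
\newcommand{\FV}{{\rm FV}}

\begin{document}

\title[Centres of finite sets in automatic groups]{Centres of finite sets in automatic groups and applications to amenable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gersten asked whether the Baumslag--Solitar group $BS(1,2)$ can be a subgroup of an automatic group. We show that it cannot if the automatic group has finite asymptotic dimension, or finite cohomological dimension over some field. In such a group every solvable subgroup meets balls in sets of polynomial size, and a finitely generated amenable subgroup is either virtually nilpotent or has a F\o lner function that eventually exceeds every iterated exponential. The same conclusions hold for groups quasi-isometric to CAT(0) groups, and for groups with a finite classifying space whose homological filling functions are all polynomially bounded.

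The proofs come from a Helly-type theorem. In dimension $d$ we assign equivariantly to every $(d+1)$-tuple of elements a hull of polynomial size, in such a way that the $d+2$ hulls determined by any $d+2$ elements have a common point.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a group with a fixed finite symmetric generating set. We write $|g|$ for word length, $\d(g,h)=|g^{-1}h|$ for the word metric, and $B(r)$ for the ball of radius $r$ about the identity.

A subgroup $A\leq G$ has \emph{polynomial relative growth} if $|A\cap B(r)|$ is bounded by a polynomial in $r$. We call $G$ \emph{finite-dimensional} if it has finite asymptotic dimension, or finite cohomological dimension over some field. Our main result is the following.

\begin{thm}\label{thm:summary}
Let $G$ be a finite-dimensional automatic group.
\begin{enumerate}
\item[{\rm (i)}] Every $a\in G$ with $|a^n|=n^{o(1)}$ has finite order. In particular, $G$ contains no Baumslag--Solitar group $BS(p,q)$ with $|p|\neq|q|$.
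\item[{\rm (ii)}] Every virtually solvable subgroup of $G$ has polynomial relative growth. If it is finitely generated, it is virtually nilpotent.
\item[{\rm (iii)}] A finitely generated amenable subgroup of $G$ is either virtually nilpotent, or its F\o lner function eventually exceeds every iterated exponential.
\item[{\rm (iv)}] If $G$ has finite Assouad--Nagata dimension, then every amenable subgroup of $G$ has polynomial relative growth.
\item[{\rm (v)}] There are $d\in\N$ and a polynomial $P$ such that, for all finite non-empty $T,U\subseteq G$,
$$|TU|\geq \frac{|T|^{1/(d+1)}\,|U|}{P(\diam U)}.$$
\end{enumerate}
\end{thm}

Automatic groups were introduced in \cite{ECHLPT} as a class, much wider than that of hyperbolic groups, in which one can compute with finite state automata. Many groups are now known to be automatic. For instance, Antol\'in and Ciobanu \cite{AC} showed that geodesic biautomatic structures lift from parabolic subgroups to relatively hyperbolic groups, and finite asymptotic dimension lifts as well by a theorem of Osin \cite{Osin}. Much less is known in the opposite direction, that is, about the groups which cannot occur inside an automatic group. The classical restrictions on subgroups are proved for \emph{bi}automatic groups, and they depend on comparing normal forms with their left translates. An automatic structure gives no control over such translates. The point of this paper is that finiteness of dimension can replace this missing control.

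We know of no automatic group that fails to be finite-dimensional. A natural candidate, Thompson's group $F$, was recently shown not to be automatic \cite{F}.

We now place the parts of Theorem \ref{thm:summary} in context and state their applications. Formal definitions are given in Section \ref{sec:prelim}.

\subsection{Solvable subgroups and distortion}

Gersten and Short \cite{GS} proved that cyclic subgroups of a biautomatic group are undistorted. They deduced that polycyclic subgroups are virtually abelian, and that
$$BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle,\qquad p,q\neq 0,\quad |p|\neq|q|,$$
is not a subgroup. Whether $BS(1,2)$ can be a subgroup of an automatic group is a problem of Gersten \cite{Ger92}, recorded as (H9) in \cite{BMS}. In dimension two the answer is negative because loops have unique homological fillings; see \cite{Ger96}. This argument was extended in \cite{HM} to subgroups whose dimension equals that of the ambient group. It says nothing about a two-dimensional subgroup of a group of larger dimension. Theorem \ref{thm:summary}(i) settles the problem in every finite dimension.

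It is proved in \cite[Chapter 10]{ECHLPT} that ${\rm SL}_n(\Z)$ is not automatic for $n\geq3$. We obtain a much stronger statement.

\begin{cor}\label{cor:lattices}
Let $\Lambda$ be an irreducible non-uniform lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least two. Then every homomorphism from $\Lambda$ to a finite-dimensional automatic group has finite image.
\end{cor}

The hypothesis on dimension is automatically satisfied in Kropholler's class ${\bf H}\mathfrak F$, which contains all countable linear groups \cite{Kro}.

\begin{cor}\label{cor:HF}
Let $G$ be an automatic group that is linear or, more generally, belongs to ${\bf H}\mathfrak F$. Then the conclusions of Theorem \ref{thm:summary} hold, and every elementary amenable subgroup of $G$ has polynomial relative growth.
\end{cor}

\subsection{Amenable subgroups and product sets}

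Amenable subgroups of CAT(0) groups are virtually abelian \cite{AB}, and amenable subgroups of groups with the Rapid Decay property have polynomial growth \cite{Jol}. Parts (iii) and (iv) of Theorem \ref{thm:summary} are statements of this kind for groups that are not known to have either property. Part (iii) covers, for example, the first Grigorchuk group \cite{Gri}.

\begin{cor}\label{cor:intermediate}
Let $A$ be a finitely generated subgroup of a finite-dimensional automatic group. If the growth function of $A$ is eventually at most $\exp(n^\alpha)$ for some $\alpha<1$, then $A$ is virtually nilpotent.
\end{cor}

Sapir \cite{Sap} observed that Rapid Decay implies $|TU|\geq|T||U|/P(r)$ for $U\subseteq B(r)$. Part (v) is the same inequality with a smaller exponent on $|T|$.

\subsection{Quasi-isometries and filling functions}

We use an automatic structure only through the combing that it defines. Our hypotheses are therefore geometric.

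\begin{thm}\label{thm:qi}
The conclusions of Theorem \ref{thm:summary} hold for every finite-dimensional group with a combing of polynomial length. They also hold for every finitely generated group that is quasi-isometric to such a group, in particular for every group quasi-isometric to a CAT(0) group.
\end{thm}

The combing, in turn, is needed only to fill cycles efficiently. Let $\FV^j$ denote the homological filling function for $(j-1)$-cycles.

\begin{thm}\label{thm:filling}
Let $G$ be the fundamental group of a finite aspherical simplicial complex of dimension $d$. If $\FV^2,\dots,\FV^d$ are bounded by polynomials, then the conclusions of Theorem \ref{thm:summary} hold for $G$.
\end{thm}

So an exponentially distorted cyclic subgroup, or a solvable subgroup of exponential growth, always forces a superpolynomial filling function in some dimension. For non-uniform lattices of higher rank, much more precise results were obtained from the geometry of the symmetric space by Epstein and Thurston \cite[Chapter 10]{ECHLPT} and by Leuzinger and Young \cite{LY}. Their results also show that the first superpolynomial filling function can occur in an arbitrarily high dimension.

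\subsection{Construction of centres}

In a tree, any three points have a median, which lies on the geodesic between each two of them. Dru\c tu and Sapir \cite{DS} and Sapir \cite{Sap} isolated versions of this property for triangles in groups, and used them to prove Rapid Decay. Our main tool, the Hull Lemma (Lemma \ref{lem:hull}), is a version for $d+2$ points in dimension $d$. Its proof is the chain-level argument behind the theorem of Knaster, Kuratowski and Mazurkiewicz \cite{KKM}.

In Section \ref{sec:bary} we apply the Hull Lemma to independent random points. The centre of $d+2$ such points is almost determined by any $d+1$ of them, and this forces it to be concentrated on a set of polynomial size. Since the construction is equivariant, no finite set can be almost invariant under too many elements.

Two questions are left open. We do not remove the hypothesis on dimension, so Gersten's problem remains open for automatic groups of infinite dimension, should any exist. Nor do we decide whether an automatic group can contain the integral Heisenberg group. That group satisfies the hypotheses of Theorem \ref{thm:filling}, so `nilpotent' cannot be replaced by `abelian' in the generality in which we work.

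\section{Preliminaries}\label{sec:prelim}

All polynomials used as bounds have non-negative integer coefficients. For a tuple $x=(x_0,\dots,x_n)$ of elements of $G$, we write $\diam x$ for the diameter of its set of entries, and $x^{(i)}$ for the tuple obtained by deleting $x_i$. The group $G$ acts freely on tuples by left multiplication.

\subsection{Chains}

Fix a field $\kk$. For a set $Y$, let $C_*(Y)$ be the augmented oriented chain complex, over $\kk$, of the full simplex with vertex set $Y$. Thus $C_n(Y)$ is spanned by symbols $[y_0,\dots,y_n]$, which are alternating and vanish when two entries coincide, and $C_{-1}(Y)=\kk$ is spanned by the empty simplex. Chain maps are always required to be the identity in degree $-1$. Every map $f\colon Y\to Y'$ induces a chain map $f_*$.

For a chain $c$, let $\|c\|$ be the number of simplices with non-zero coefficient in $c$, and let $V(c)$ be the set of their vertices. For $K\geq 0$, let $R^K_*\subseteq C_*(G)$ be the subcomplex spanned by the simplices of diameter at most $K$.

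\subsection{Dimension}

Recall that $G$ has \emph{asymptotic dimension} at most $d$ if, for every $\rho\geq1$, there is a cover of $G$ by sets of uniformly bounded diameter such that each point lies in at most $d+1$ of the sets, and each ball of radius $\rho$ lies in one of them. If the diameters can be taken to be at most $c\rho$, with $c$ independent of $\rho$, then $G$ has \emph{Assouad--Nagata dimension} at most $d$.

The next definition lets us treat asymptotic and cohomological dimension together. It is close to the coarse cohomological dimension of Margolis \cite{Mgs}.

\begin{defn}
We say that $G$ satisfies $({\rm D}_d)$ if for every $K$ there are a constant $L$ and a chain map $\theta\colon R^K_*\to C_*(G)$ such that $\theta$ vanishes in degree $d+1$, and $V(\theta c)\subseteq V(c)B(L)$ for every chain $c$.
\end{defn}

The map $\theta$ is not required to be equivariant.

\begin{lem}\label{lem:dimension}
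The group $G$ satisfies $({\rm D}_d)$ in each of the following cases:
\begin{enumerate}
\item[{\rm (a)}] $\cd_\kk G\leq d$;
\item[{\rm (b)}] $G$ has asymptotic dimension at most $d$;
\item[{\rm (c)}] $G$ is quasi-isometric to a group satisfying $({\rm D}_d)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $S_*$ be the augmented standard resolution, in which $S_n$ has basis $G^{n+1}$. Let $P_*$ be an augmented projective resolution of $\kk$ over $\kk G$ of length at most $d$. There are equivariant chain maps $\alpha\colon S_*\to P_*$ and $\alpha'\colon P_*\to S_*$, and a natural equivariant chain map $\pi\colon S_*\to C_*(G)$. Fix a total order on $G$. Listing the vertices of a simplex in increasing order defines a chain map $\iota\colon C_*(G)\to S_*$.

The composition $\theta=\pi\alpha'\alpha\iota$ vanishes in all degrees greater than $d$. There are only finitely many $G$-orbits of tuples of diameter at most $K$ with at most $d+1$ entries. Since $\pi\alpha'\alpha$ is equivariant, a constant $L$ exists.

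(b) Take a cover as above with $\rho\geq K$. Choose a point $p(W)$ in each member $W$, and for each $g\in G$ choose a member $W_g\supseteq gB(K)$. The map $f(g)=p(W_g)$ moves points a bounded distance. If $\sigma$ is a simplex of diameter at most $K$, then all the sets $W_g$ with $g\in V(\sigma)$ contain $V(\sigma)$, so at most $d+1$ of them are distinct. Hence $\theta=f_*$ vanishes on $R^K_{d+1}$.

(c) Let $u\colon G\to G'$ be a quasi-isometry with quasi-inverse $v$. Given $K$, choose $K'$ such that $u_*$ maps $R^K_*$ into the corresponding complex $R^{K'}_*$ of $G'$, and let $\theta'$ be the map provided for $K'$. Then $\theta=v_*\theta'u_*$ has the required properties.
\end{proof}

\subsection{Combings}

\begin{defn}
A \emph{combing of polynomial length} is a sequence of maps $f_t\colon G\to G$, $t=0,1,2,\dots$, for which there are a constant $\lambda\geq1$ and a polynomial $Q$ such that, for all $g,h\in G$ and all $t$,
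\begin{enumerate}
\item[(C1)] $f_0(g)=1$, and $f_t(g)=g$ whenever $t\geq Q(|g|)$;
\item[(C2)] $\d(f_t(g),f_{t+1}(g))\leq\lambda$;
\item[(C3)] $\d(f_t(g),f_t(h))\leq\lambda\,\d(g,h)$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:combings}
Automatic groups and CAT(0) groups have combings of polynomial length. Having such a combing is invariant under quasi-isometry.
\end{lem}

\begin{proof}
An automatic group has an automatic structure with a unique word for each element \cite[Theorem 2.5.1]{ECHLPT}. The words of adjacent elements synchronously fellow travel \cite[Theorem 2.3.5]{ECHLPT}, and their lengths differ by a bounded amount \cite[Lemma 2.3.9]{ECHLPT}. Let $f_t(g)$ be the element represented by the first $t$ letters of the word for $g$, or by the whole word if it is shorter. This is a combing with $Q$ linear. For CAT(0) groups one follows geodesics from a base point \cite{AlBr}.

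Let $u\colon G\to G'$ be a quasi-isometry with quasi-inverse $v$, and let $(f'_t)$ be a combing of $G'$ with polynomial $Q'$. Put $f_0(g)=1$, put $f_t(g)=vf'_tu(g)$ for $0<t\leq Q'(|u(g)|)$, and put $f_t(g)=g$ for larger $t$. Then $f_t$ is at uniformly bounded distance from $vf'_tu$. As distinct elements are at distance at least $1$, conditions (C1)--(C3) hold for suitable $\lambda$ and $Q$.
\end{proof}

\section{Constructing equivariant chains from combings}\label{sec:chains}

A combing has a preferred base point, and it need not be compatible with left multiplication. In this section we use it to span all tuples by chains in an equivariant way. The construction is the usual iterated coning; compare \cite{Alo} and \cite{Mey}.

\begin{defn}
We say that $G$ satisfies $({\rm S}_d)$ if there are a constant $K$, a polynomial $P$, and $G$-equivariant maps $F\colon G^{n+1}\to R^K_n$ for $0\leq n\leq d+1$, such that $F(g)=[g]$ and
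\begin{align}
\partial F(x)&=\sum_{i=0}^n(-1)^iF(x^{(i)}) &&\text{for } x\in G^{n+1},\ 1\leq n\leq d+1,\label{eq:boundary}\\
\|F(x)\|&\leq P(\diam x) &&\text{for } x\in G^{n+1},\ 0\leq n\leq d.\label{eq:size}
\end{align}
We call $G$ \emph{$d$-tame} if it satisfies both $({\rm D}_d)$ and $({\rm S}_d)$ over the same field.
\end{defn}

\begin{lem}\label{lem:cone}
Let $(f_t)$ be a combing as in {\rm (C1)--(C3)}, let $n\geq0$, and let $\rho\in\N$. Every cycle $z\in R^K_n$ with $V(z)\subseteq B(\rho)$ is the boundary of a chain $c\in R^{\lambda K+\lambda}_{n+1}$ with
$$\|c\|\leq(n+1)Q(\rho)\|z\|\quad\text{and}\quad V(c)\subseteq B(\lambda Q(\rho)).$$
\end{lem}

\begin{proof}
Fix a total order on $G$. For $y_0<\dots<y_m$ define the prism
$$h_t[y_0,\dots,y_m]=\sum_{i=0}^m(-1)^i[f_t(y_0),\dots,f_t(y_i),f_{t+1}(y_i),\dots,f_{t+1}(y_m)],$$
and let $h_t=0$ in degree $-1$. The standard prism identity reads $\partial h_t+h_t\partial=(f_{t+1})_*-(f_t)_*$. By (C2) and (C3), $h_t$ maps $R^K_*$ into $R^{\lambda K+\lambda}_{*+1}$.

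Let $\tau=Q(\rho)$. Then $(f_\tau)_*z=z$ by (C1). Also $(f_0)_*z=0$, because $f_0$ is constant and $z$ is a cycle in the augmented complex. Therefore $c=\sum_{t<\tau}h_tz$ has boundary $z$. The bound on $\|c\|$ is clear, and the bound on $V(c)$ follows from (C1) and (C2).
\end{proof}

\begin{prop}\label{prop:combing}
A group with a combing of polynomial length satisfies $({\rm S}_d)$ for every $d$ and over every field.
\end{prop}

\begin{proof}
We construct $F$ on $G^{n+1}$ by induction on $n$, along with a constant $K_n$ and a polynomial $P_n$ such that
$$F(x)\in R^{K_n}_n,\qquad \|F(x)\|\leq P_n(\diam x),\qquad V(F(x))\subseteq x_0B(P_n(\diam x)).$$
For $n=0$ we set $F(g)=[g]$.

Suppose that $F$ has been defined on $G^{n+1}$, and let $x=(1,x_1,\dots,x_{n+1})$ have diameter $r$. The chain $z=\sum_i(-1)^iF(x^{(i)})$ is a cycle in $R^{K_n}_n$. It satisfies $\|z\|\leq(n+2)P_n(r)$ and $V(z)\subseteq B(r+P_n(r))$. Let $F(x)$ be the chain with boundary $z$ given by Lemma \ref{lem:cone}. Its size and radius are bounded by a polynomial in $r$.

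Each orbit of tuples contains exactly one tuple with first entry $1$. So $F$ extends uniquely to an equivariant map on $G^{n+2}$, and the extension satisfies \eqref{eq:boundary}.
\end{proof}

Suppose now that $G$ acts freely and cocompactly on a contractible simplicial complex $E$. Then $\FV^j(m)$ is the least number such that every integral $(j-1)$-cycle in $E$ of $\ell^1$-norm at most $m$ bounds an integral $j$-chain of $\ell^1$-norm at most $\FV^j(m)$.

\begin{prop}\label{prop:filling}
If $\FV^2,\dots,\FV^d$ are bounded by polynomials, then $G$ satisfies $({\rm S}_d)$ over every field.
\end{prop}

\begin{proof}
Fix a vertex $v$ of $E$. We first define equivariant maps $\widetilde F$, with values in the integral chains of $E$, that satisfy \eqref{eq:boundary}. As before, it is enough to define them on tuples with first entry $1$. Let $\widetilde F(1)=v$, and let $\widetilde F(1,g)$ be a shortest edge path from $v$ to $gv$. For $2\leq n\leq d+1$, let $\widetilde F(x)$ be a filling of least norm of the cycle $\sum_i(-1)^i\widetilde F(x^{(i)})$. By induction, the norm of $\widetilde F(x)$ is bounded by a polynomial in $\diam x$ for $n\leq d$.

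Choose an equivariant map $\omega$ from the vertices of $E$ to $G$ with $\omega(v)=1$. By cocompactness, the images of simplices have diameter at most some $K$. The chains $F=\omega_*\widetilde F$, with coefficients mapped to $\kk$, are as required.
\end{proof}

\section{Constructing hulls and centres}\label{sec:hull}

\begin{lem}[Hull Lemma]\label{lem:hull}
Let $G$ be $d$-tame. There are a polynomial $M$ and, for each $x\in G^{d+1}$, a finite set $\Hull(x)\subseteq G$, with the following properties.
\begin{enumerate}
\item[{\rm (H1)}] $\Hull(gx)=g\,\Hull(x)$ for all $g\in G$.
\item[{\rm (H2)}] $|\Hull(x)|\leq M(\diam x)$.
\item[{\rm (H3)}] For every $x\in G^{d+2}$, we have $\bigcap_{i=0}^{d+1}\Hull(x^{(i)})\neq\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$, $P$ and $F$ be given by $({\rm S}_d)$, and let $\theta$ and $L$ be given by $({\rm D}_d)$ for this $K$. For a tuple $x$ and a non-empty set $I$ of indices, let $x_I$ be the corresponding subtuple, with entries in their original order. For $x\in G^{d+1}$ define
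$$\Hull(x)=\bigcup_{I}V(F(x_I))\,B(L).$$
Property (H1) holds because $F$ is equivariant. By \eqref{eq:size}, property (H2) holds with $M=2^{d+1}(d+1)|B(L)|\,P$.

To prove (H3), fix $x\in G^{d+2}$ and let $J=\{0,\dots,d+1\}$. For $I\subseteq J$, let $[I]\in C_*(J)$ be the simplex $I$ with its vertices in increasing order. By \eqref{eq:boundary}, the rule $\varphi[I]=F(x_I)$ defines a chain map $\varphi\colon C_*(J)\to R^K_*$.

Suppose that the intersection in (H3) is empty. Then each $g\in G$ can be given a label $\ell(g)\in J$ such that
\begin{equation}\label{eq:label}
g\notin\Hull(x^{(\ell(g))}).
\end{equation}
Consider the chain map $\psi=\ell_*\theta\varphi\colon C_*(J)\to C_*(J)$.

\medskip
\textbf{Claim.} $\psi[I]=[I]$ for every proper subset $I$ of $J$.

This holds for $I=\emptyset$, and we argue by induction on $|I|$. Let $I$ be non-empty. If $i\in J-I$, then $x_I$ is a subtuple of $x^{(i)}$, so
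$$V(\theta\varphi[I])\subseteq V(F(x_I))B(L)\subseteq\Hull(x^{(i)}).$$
By \eqref{eq:label}, no vertex of $\theta\varphi[I]$ has label $i$. Hence $\psi[I]$ is a chain of degree $|I|-1$ with vertices in $I$, that is, $\psi[I]=a[I]$ for some $a\in\kk$. The induction hypothesis gives $a\,\partial[I]=\psi\partial[I]=\partial[I]$. Since $\partial[I]\neq0$, we get $a=1$, and the claim follows.
\medskip

By the claim, $\partial\psi[J]=\psi\partial[J]=\partial[J]\neq0$. On the other hand $\psi[J]=0$, because $\theta$ vanishes in degree $d+1$. This contradiction proves (H3).
\end{proof}

Since $G$ acts freely on $G^{d+2}$, properties (H1) and (H3) allow us to choose an equivariant map
$$\zeta\colon G^{d+2}\to G\quad\text{with}\quad \zeta(x)\in\bigcap_{i=0}^{d+1}\Hull(x^{(i)}).$$
We call $\zeta(x)$ the \emph{centre} of $x$.

\section{Barycentres and product sets}\label{sec:bary}

In Sections \ref{sec:bary}--\ref{sec:amenable} the group $G$ is $d$-tame, and $\Hull$, $M$ and $\zeta$ are as in Section \ref{sec:hull}. A \emph{measure} means a finitely supported probability measure on $G$. The group acts on functions by $(gf)(h)=f(g^{-1}h)$.

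For a measure $\mu$ and $c\in G$, let
$$p_\mu(c)=\mu^{d+1}\{x\in G^{d+1}: c\in\Hull(x)\},$$
and define the \emph{barycentre} of $\mu$ to be the measure $\beta(\mu)=\zeta_*(\mu^{d+2})$. Here $\mu^n$ denotes the product measure on $G^n$.

We need the inequality of Loomis and Whitney \cite{LW}. If $(Y,\mu)$ is a finite probability space, $E\subseteq Y^{n+1}$, and $E_i\subseteq Y^n$ is the projection of $E$ that forgets the $i$th coordinate, then
\begin{equation}\label{eq:LW}
\mu^{n+1}(E)^n\leq\prod_{i=0}^n\mu^n(E_i).
\end{equation}
This is usually stated for the uniform measure. The case of rational weights follows by replacing each point with several copies, and the general case follows by continuity.

\begin{lem}\label{lem:popular}
If $\diam(\supp\mu)\leq r$, then
$$\sum_{c\in G}p_\mu(c)\leq M(r)\qquad\text{and}\qquad \beta(\mu)(c)\leq p_\mu(c)^{1+\frac1{d+1}}\ \text{ for all }c\in G.$$
In particular, there is $c\in G$ with $p_\mu(c)\geq M(r)^{-(d+1)}$.
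\end{lem}

\begin{proof}
The sum is the expected size of the hull of a random tuple, so the first inequality follows from (H2).

Let $E$ be the set of $x\in(\supp\mu)^{d+2}$ with $\zeta(x)=c$. Every tuple in a projection $E_i$ has $c$ in its hull, so $\mu^{d+1}(E_i)\leq p_\mu(c)$. Now \eqref{eq:LW}, with $n=d+1$, gives the second inequality.

Summing it over $c$, we obtain $1\leq M(r)\max_cp_\mu(c)^{1/(d+1)}$.
\end{proof}

The last statement is an analogue of B\'ar\'any's first selection lemma \cite{Bar}, which finds a point in many of the simplices spanned by a finite subset of Euclidean space. Combined with equivariance, it gives the inequality for product sets.

\begin{thm}\label{thm:product}
Let $T,U\subseteq G$ be finite and non-empty, with $\diam U\leq r$. Then
$$|T|\leq M(r)^{d+2}\left(\frac{|TU|}{|U|}\right)^{d+1}.$$
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:popular} to the uniform measure on $U$. We get a point $c$ that lies in the hulls of at least $M(r)^{-(d+1)}|U|^{d+1}$ tuples from $U^{d+1}$.

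Consider the pairs $(x,c')$ with $x\in(TU)^{d+1}$, $\diam x\leq r$ and $c'\in\Hull(x)$. By (H2), there are at most $M(r)|TU|^{d+1}$ of them. By (H1), for each $t\in T$ there are at least $M(r)^{-(d+1)}|U|^{d+1}$ such pairs with $c'=tc$. The points $tc$ are distinct, so
$$|T|\,M(r)^{-(d+1)}|U|^{d+1}\leq M(r)\,|TU|^{d+1}.\qedhere$$
\end{proof}

\begin{thm}\label{thm:bary}
Let $\mu$ be a measure with $\diam(\supp\mu)\leq r$.
\begin{enumerate}
\item[{\rm (a)}] For every $g\in G$, we have $\|g\beta(\mu)-\beta(\mu)\|_1\leq(d+2)\|g\mu-\mu\|_1$.
\item[{\rm (b)}] For every $\e>0$ there is $\Theta\subseteq G$ with $\beta(\mu)(\Theta)\geq1-\e$ and
$$|\Theta|\leq\e^{-(d+1)}M(r)^{d+2}.$$
\item[{\rm (c)}] At most $16^{d+1}M(r)^{2d+4}$ elements $g\in G$ satisfy $\|g\mu-\mu\|_1\leq\frac1{2(d+2)}$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Since $\zeta$ is equivariant, $g\beta(\mu)=\beta(g\mu)$. Changing one factor at a time shows that $\|(g\mu)^{d+2}-\mu^{d+2}\|_1\leq(d+2)\|g\mu-\mu\|_1$. Pushing forward by $\zeta$ does not increase the norm.

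(b) Let $\eta=(\e/M(r))^{d+1}$ and $\Theta=\{c:p_\mu(c)\geq\eta\}$. By Lemma \ref{lem:popular}, $|\Theta|\leq M(r)/\eta$, and
$$\beta(\mu)(G-\Theta)\leq\eta^{\frac1{d+1}}\sum_cp_\mu(c)\leq\e.$$

(c) Write $\nu=\beta(\mu)$, and take $\Theta$ as in (b) with $\e=1/4$. If $g$ satisfies the inequality in (c), then $\|g\nu-\nu\|_1\leq1/2$ by (a). So the measures $\nu$ and $g\nu$ differ by at most $1/4$ on every set, and
$$\nu(g\Theta)\geq(g\nu)(g\Theta)-\tfrac14=\nu(\Theta)-\tfrac14\geq\tfrac12.$$
As $\nu(\Theta)\geq3/4$, the sets $\Theta$ and $g\Theta$ meet. Hence $g\in\Theta\Theta^{-1}$, a set with at most $|\Theta|^2$ elements.
\end{proof}

\section{Solvable subgroups}\label{sec:solvable}

For $A\leq G$, write $\gamma_A(r)=|A\cap B(r)|$. Note that a coset $gA$ meets $B(r)$ in at most $\gamma_A(2r)$ elements. The following proof uses dissociated sets, a standard device of additive combinatorics \cite{TV}.

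\begin{prop}\label{prop:abelian}
Let $N\lhd A\leq G$ with $A/N$ abelian. If $N$ has polynomial relative growth, then so does $A$.
\end{prop}

\begin{proof}
Let $r$ be a large integer. Call a sequence $a_1,\dots,a_m$ in $A\cap B(r)$ \emph{dissociated} if the $2^m$ products $a_1^{e_1}\cdots a_m^{e_m}$, with $e_i\in\{0,1\}$, lie in distinct cosets of $N$. The terms of such a sequence are distinct, so we can choose one of maximal length $m$.

By maximality, appending any $a\in A\cap B(r)$ creates a coincidence between two products, exactly one of which involves $a$. So $a$ is congruent modulo $N$ to a product $a_1^{e_1}\cdots a_m^{e_m}$ with $e_i\in\{-1,0,1\}$. Hence
\begin{equation}\label{eq:span}
\gamma_A(r)\leq3^m\gamma_N(2r).
\end{equation}
It remains to bound $2^m$ by a polynomial in $r$.

Let $l=\min\{m,r\}$, and let $T$ be the set of the $2^l$ products $a_1^{e_1}\cdots a_l^{e_l}$ with $e_i\in\{0,1\}$. Then $1\in T\subseteq B(r^2)$. For $j\leq r^2$, the product set $T^j$ lies in $B(r^4)$. Since $A/N$ is abelian, $T^j$ meets at most $(j+1)^l$ cosets of $N$. Thus, for large $r$,
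$$|T^{r^2}|\leq(r^2+1)^r\,\gamma_N(2r^4)\leq2^{r^2}.$$
It follows that $|T^{j+1}|\leq2|T^j|$ for some $0\leq j<r^2$. Applying Theorem \ref{thm:product} to $T$ and $U=T^j$, we obtain
$$2^l\leq2^{d+1}M(2r^4)^{d+2}.$$
For large $r$ the right-hand side is less than $2^r$, so $l=m$. This is the required bound on $2^m$, and \eqref{eq:span} completes the proof.
\end{proof}

\begin{thm}\label{thm:solvable}
Every virtually solvable subgroup of $G$ has polynomial relative growth. If it is finitely generated, it is virtually nilpotent.
\end{thm}

\begin{proof}
For solvable subgroups, apply Proposition \ref{prop:abelian} along the derived series, starting from the trivial subgroup. If $A_0$ has finite index in $A$, then $\gamma_A(r)\leq[A:A_0]\,\gamma_{A_0}(2r)$.

A finitely generated subgroup of polynomial relative growth has polynomial growth in its own word metric. So it is virtually nilpotent by Gromov's theorem \cite{Gro}.
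\end{proof}

\begin{cor}\label{cor:distortion}
If $a\in G$ and $|a^n|=n^{o(1)}$, then $a$ has finite order. In particular, if $ta^pt^{-1}=a^q$ for some $t\in G$ and non-zero integers with $|p|\neq|q|$, then $a$ has finite order.
\end{cor}

\begin{proof}
Let $r_n=\max_{1\leq i\leq n}|a^i|$, so that $r_n=n^{o(1)}$. If $a$ had infinite order, then $\gamma_{\langle a\rangle}(r_n)\geq n$ for all $n$, contrary to Theorem \ref{thm:solvable}.

For the second statement we may assume that $|p|<|q|$. Write an integer $n$ as $qm+e$, with $|m|\leq|n|/|q|$ and $|e|<|q|$. Then $a^n=ta^{pm}t^{-1}a^e$, and $|pm|\leq|p/q|\,|n|$. Iterating this gives $|a^n|=O(\log n)$ as $n\to\infty$.
\end{proof}

\section{Amenable subgroups}\label{sec:amenable}

\subsection{F\o lner functions}

Let $A\leq G$ be an amenable subgroup with a finite symmetric generating set $S$. Put $s=|S|$, and let $B_S(n)$ be the ball of radius $n$ in $A$ with respect to $S$. For a finitely supported function $f$ on $G$, set
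$$\|\nabla f\|=\sum_{a\in S}\|af-f\|_1.$$
The \emph{F\o lner function} of $A$ is defined, for real $n\geq1$, by
$$\Fol(n)=\min\{|U|:\ \emptyset\neq U\subseteq A,\ \|\nabla1_U\|\leq|U|/n\}.$$
We write $\exp_k$ for the $k$-fold iterate of the exponential function.

We use two standard facts, whose proofs we include. The second is the ball-growing argument of \cite{LR}.

\begin{lem}\label{lem:coarea}
Let $f\geq0$ be a non-zero finitely supported function on $G$ with $\|\nabla f\|\leq\|f\|_1/n$. Then $\Fol(n)\leq|\supp f|$.
\end{lem}

\begin{proof}
We have $\|\nabla f\|=\int_0^\infty\|\nabla1_{\{f>t\}}\|\,dt$ and $\|f\|_1=\int_0^\infty|\{f>t\}|\,dt$. So some non-empty level set $U$ satisfies $\|\nabla1_U\|\leq|U|/n$. Both sides of this inequality are additive over the cosets $Ag$, so some non-empty intersection $U\cap Ag$ satisfies it as well. Right translation by $g^{-1}$ moves this set into $A$ and preserves both sides.
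\end{proof}

\begin{lem}\label{lem:growing}
Let $0<\e\leq1$, and let $U\subseteq A$ be finite and non-empty with $\|\nabla1_U\|\leq\e|U|$. Then there is a non-empty set $U'\subseteq B_S(2\e^{-1}\log|U|)$ with $\|\nabla1_{U'}\|\leq(1+4s)\e|U'|$.
\end{lem}

\begin{proof}
We partition $U$ into pieces, one at a time. Let $W$ be the part of $U$ that has not yet been assigned, choose $u\in W$, and put $W_j=W\cap B_S(j)u$. The next piece is $W_j$, where $j\geq0$ is least such that $|W_{j+1}|\leq(1+\e)|W_j|$. Since $(1+\e)^j\leq|U|$, we have $j\leq2\e^{-1}\log|U|$.

Let $U_1,\dots,U_l$ be the resulting pieces. Suppose that $a\in S$ and that $g$ and $ag$ lie in different pieces, the earlier of which is $U_i$. Then one of these two points lies in the set $W_{j+1}-W_j$ considered when $U_i$ was chosen. That set has at most $\e|U_i|$ points. So there are at most $2s\e|U|$ such pairs $(a,g)$ in total, and each contributes $2$ to $\sum_i\|\nabla1_{U_i}\|$. Therefore
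$$\sum_i\|\nabla1_{U_i}\|\leq\|\nabla1_U\|+4s\e|U|\leq(1+4s)\e\sum_i|U_i|.$$
Some piece satisfies the required inequality, and we take $U'$ to be its right translate by the corresponding $u^{-1}$.
\end{proof}

Lemma \ref{lem:growing} bounds the diameter of a F\o lner set by the logarithm of its size, while taking barycentres bounds its size by a polynomial in its diameter. Together they give a recursive inequality.

\begin{prop}\label{prop:recursion}
There are constants $C\geq2$ and $D\geq1$ such that, for all $n\geq2$,
$$\Fol(n)\leq\bigl(n+\log\Fol(Cn)\bigr)^D.$$
\end{prop}

\begin{proof}
Let $C=2(d+2)(1+4s)+4s$ and $\e=1/(Cn)$. Choose $U$ realizing $\Fol(Cn)$, let $U'$ be given by Lemma \ref{lem:growing}, and let $\mu$ be the uniform measure on $U'$. Then $\|\nabla\mu\|\leq(1+4s)\e$. With $\kappa=\max_{a\in S}|a|$, the diameter of $U'$ in $G$ is at most
$$r=4\kappa\,Cn\log\Fol(Cn).$$

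Let $\nu=\beta(\mu)$, let $\Theta$ be the set given by Theorem \ref{thm:bary}(b) for this $\e$, and put $f=\nu\cdot1_\Theta$. Then $\|\nu-f\|_1\leq\e$, so $\|f\|_1\geq1/2$. By Theorem \ref{thm:bary}(a),
$$\|\nabla f\|\leq\|\nabla\nu\|+2s\e\leq(d+2)(1+4s)\e+2s\e=\frac1{2n}\leq\frac{\|f\|_1}{n}.$$
Lemma \ref{lem:coarea} now gives $\Fol(n)\leq|\Theta|\leq(Cn)^{d+1}M(r)^{d+2}$. The right-hand side is a polynomial in $n$ and $\log\Fol(Cn)$, and the proposition follows.
\end{proof}

\begin{thm}\label{thm:folner}
If $A$ is not virtually nilpotent, then for every $k$ we have $\Fol(n)\geq\exp_k(n)$ for all sufficiently large $n$.
\end{thm}

\begin{proof}
Let $U$ realize $\Fol(n)$. For $g\in B_S(n)$, the triangle inequality gives $\|1_{gU}-1_U\|_1\leq|U|$, so $gU$ meets $U$. Hence $|B_S(n)|\leq\Fol(n)^2$.

By the refinement of Gromov's theorem due to van den Dries and Wilkie \cite{DW}, a group whose growth function is bounded by a fixed polynomial at infinitely many radii is virtually nilpotent. So $\Fol$ eventually exceeds every polynomial.

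Put $\phi=\Fol^{1/(3D)}$. Then $\phi(n)\geq n^2$ for large $n$, and Proposition \ref{prop:recursion} reads
$$\phi(n)^3\leq n+3D\log\phi(Cn).$$
It follows that $\phi(Cn)\geq\exp\phi(n)$ for large $n$. Applying this $k$ times, we obtain
$$\Fol(n)\geq\phi(n)\geq\exp_k\bigl(\phi(n/C^k)\bigr)\geq\exp_k(n)$$
for all sufficiently large $n$.
\end{proof}

\subsection{Finite Assouad--Nagata dimension}

With linear control on covers, the second alternative in Theorem \ref{thm:summary}(iii) cannot occur. The averaging argument that produces the measure $\mu$ below is due to Nowak \cite{Now}.

\begin{thm}\label{thm:nagata}
Suppose that $G$ has finite Assouad--Nagata dimension. Then there is a polynomial that bounds $\gamma_A$ for every amenable subgroup $A\leq G$.
\end{thm}

\begin{proof}
Let $e$ be the Assouad--Nagata dimension, and let $c$ be the associated constant. Given $r\geq1$, put $\rho=8(e+1)(d+2)r$. Take a cover of $G$ at scale $\rho$, with multiplicity at most $e+1$ and diameters at most $c\rho$, and choose a point $p(W)$ in each member $W$. Define
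$$w_g=\sum_W\min\{\rho,\d(g,G-W)\}\,1_{\{p(W)\}},\qquad \xi_g=\frac{w_g}{\|w_g\|_1}.$$
The function $w_g$ is supported in $gB(c\rho)$, and $\|w_g\|_1\geq\rho$. Each coefficient is $1$-Lipschitz in $g$, and at most $2(e+1)$ coefficients are non-zero at $g$ or at $h$. Therefore
$$\|\xi_g-\xi_h\|_1\leq\frac{2\|w_g-w_h\|_1}{\|w_g\|_1}\leq\frac{4(e+1)}{\rho}\,\d(g,h).$$

Let $\mathfrak m$ be a right-invariant mean on $\ell^\infty(A)$, and set $\mu(y)=\mathfrak m\bigl(g\mapsto\xi_g(gy)\bigr)$. This is a probability measure supported in the finite set $B(c\rho)$. For $t\in A$, right invariance gives
$$(t\mu)(y)=\mathfrak m\bigl(g\mapsto\xi_g(gt^{-1}y)\bigr)=\mathfrak m\bigl(g\mapsto\xi_{gt}(gy)\bigr).$$
So for every $t\in A\cap B(r)$ we have
$$\|t\mu-\mu\|_1\leq\sup_{g\in A}\|\xi_{gt}-\xi_g\|_1\leq\frac{4(e+1)r}{\rho}=\frac1{2(d+2)}.$$
By Theorem \ref{thm:bary}(c), $\gamma_A(r)\leq16^{d+1}M(2c\rho)^{2d+4}$. This is a polynomial in $r$ that does not depend on $A$.
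\end{proof}

\section{Proof of Theorem \ref{thm:summary} and applications}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:summary}, \ref{thm:qi} and \ref{thm:filling}]
For a $d$-tame group, conclusions (i)--(v) are given, in this order, by Corollary \ref{cor:distortion} and Theorems \ref{thm:solvable}, \ref{thm:folner}, \ref{thm:nagata} and \ref{thm:product}. So it is enough to check that each of the groups in question is $d$-tame for some $d$.

A group quasi-isometric to a finite-dimensional group satisfies $({\rm D}_d)$, for some $d$ and some field, by Lemma \ref{lem:dimension}. A group quasi-isometric to one with a combing of polynomial length satisfies $({\rm S}_d)$, for all $d$ and all fields, by Lemma \ref{lem:combings} and Proposition \ref{prop:combing}. Automatic groups and CAT(0) groups have such combings by Lemma \ref{lem:combings}. Moreover, a CAT(0) group acts with finite stabilizers on a finite-dimensional contractible simplicial complex \cite{Ont}, so it has finite cohomological dimension over $\Q$. This proves Theorems \ref{thm:summary} and \ref{thm:qi}.

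A group as in Theorem \ref{thm:filling} satisfies $({\rm D}_d)$ by Lemma \ref{lem:dimension}(a), and $({\rm S}_d)$ by Proposition \ref{prop:filling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattices}]
By a theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, $\Lambda$ contains an element $u$ of infinite order with $|u^n|=O(\log n)$. Homomorphisms between finitely generated groups are Lipschitz, so the image of $u$ has finite order by Theorem \ref{thm:summary}(i). Thus the kernel is infinite. By Margulis' normal subgroup theorem \cite{Mar}, every infinite normal subgroup of $\Lambda$ has finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HF}]
Automatic groups are of type $FP_\infty$ \cite{Alo}. A group of type $FP_\infty$ in ${\bf H}\mathfrak F$ has finite cohomological dimension over $\Q$, and its finite subgroups have bounded order \cite{Kro,KM}. So Theorem \ref{thm:summary} applies to $G$.

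Let $A\leq G$ be elementary amenable. Its Hirsch length is at most $\cd_\Q A$ \cite{Hil}, and hence is finite. By \cite{HL}, $A$ has a locally finite normal subgroup $N$ with $A/N$ virtually solvable. The bound on finite subgroups implies that $N$ is finite. The centralizer of $N$ then has finite index in $A$ and is a central extension of a virtually solvable group. So $A$ is virtually solvable, and Theorem \ref{thm:summary}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intermediate}]
We use the notation of Section \ref{sec:amenable}. For a large integer $r$ we have $|B_S(r)|\leq\exp(r^\alpha)$, so there is $j<r$ with
$$|B_S(j+1)|\leq\exp(r^{\alpha-1})\,|B_S(j)|\leq(1+2r^{\alpha-1})\,|B_S(j)|.$$
The set $U=B_S(j)$ satisfies $\|\nabla1_U\|\leq4sr^{\alpha-1}|U|$ and $|U|\leq\exp(r)$. Taking $r=\lceil(4sn)^{1/(1-\alpha)}\rceil$, we see that $A$ is amenable and that $\Fol(n)<\exp_2(n)$ for large $n$. By Theorem \ref{thm:summary}(iii), $A$ is virtually nilpotent.
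\end{proof}

\end{document}
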